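\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{proposition}[satz]{Proposition}
\newtheorem{cor}[satz]{Corollary}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ave}{\operatorname*{Ave}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{A Characterization of the Matrix Subspaces of $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ have a $1$-unconditional basis and let $X$ be a separable Banach space. We show that $E(X)$ embeds into $L_1$ if and only if, for some $1\le p\le2$, $X$ embeds into $L_p$ and the norm of $E$ is equivalent to an average of weighted $\ell_p$-norms. The estimates do not depend on the dimensions. Using two combinatorial inequalities we show that these conditions cannot be replaced by $p$-convexity and $p$-concavity, which answers a question of Schechtman. The same construction gives a Banach space that embeds into $L_s$ for all $0<s<1$ but not into $L_1$, which answers a question of Kwapie\'n.
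\end{abstract}

\section{Introduction}

The subspaces of $L_1$ with a symmetric basis are well understood: their norms are, up to equivalence, the averages of $2$-concave Orlicz norms (see \cite{BD,KS1}). Less is known when one norm is placed inside another. If $E$ has a $1$-unconditional basis $(e_i)$ and $X$ is a Banach space, then $E(X)$ is the completion of the finitely supported sequences in $X$ under
$$
\norm{(y_i)_i}_{E(X)}=\Big\|\sum_i\norm{y_i}_X\,e_i\Big\|_E .
$$
When $X$ has a basis, this is a space of matrices.

Kwapie\'n and Sch\"utt \cite{KS2} proved that for $1\le p<r\le 2$ every embedding of $\ell_r^n(\ell_p^n)$ into $L_1$ has distortion at least $cn^{1/p-1/r}$; see also Raynaud and Sch\"utt \cite{RS}. Prochno and Sch\"utt \cite{PS} showed that the spaces $\ell_M^n(\ell_N^n)$ embed uniformly into $L_1$ if $M(t)/t^p$ and $N(t)/t^2$ decrease and $N(t)/t^r$ increases, where $1<p<r<2$. Schechtman \cite{S} extended this to all $1$-unconditional basic sequences $E,F$ in $L_1$ such that $E$ is $p$-concave and $F$ is $r$-convex, $1\le p<r\le2$. He sketched an argument for Orlicz spaces when $p=r$, and asked whether the general result holds for $p=r$. On the side of necessary conditions, Kalton \cite{Ka} proved for $1\le p<2$ that $\ell_p(X)$ embeds into $L_0$ if and only if $X$ embeds into $L_p$.

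We give a condition that is necessary and sufficient for all $E$ and $X$. Let $c_p(X)$ be the infimum of all $D$ such that every finite-dimensional subspace of $X$ is $D$-isomorphic to a subspace of $L_p$. Let $\lambda_p(E)$ be the infimum of all $D$ such that for every finite $n\le\dim E$ there are $\eta_1,\dots,\eta_n\in L_1$ with
$$
\Big\|\sum_{i=1}^nx_ie_i\Big\|_E\le\int_0^1\Big(\sum_{i=1}^n|x_i\eta_i|^p\Big)^{1/p}\le D\Big\|\sum_{i=1}^nx_ie_i\Big\|_E,\qquad x\in\R^n .
$$

\begin{satz}\label{main}
Let $E$ have a finite or infinite $1$-unconditional basis and let $X$ be any Banach space. Then
$$
\frac13\inf_{1\le p\le2}\max\{\lambda_p(E),c_p(X)\}\ \le\ c_1(E(X))\ \le\ \inf_{1\le p\le 2}\lambda_p(E)\,c_p(X).
$$
In particular, if $X$ is separable, then $E(X)$ embeds into $L_1$ if and only if there is $p\in[1,2]$ such that $\lambda_p(E)<\infty$ and $X$ embeds into $L_p$.
\end{satz}

The content of the theorem is the left hand inequality. Since the constant is absolute, it also characterizes uniform embeddability of arbitrary sequences $E_n(X_n)$ of finite-dimensional spaces. To prove it we test an embedding of $E(X)$ on $p$-stable random matrices and find, for every $p$, that one of the two numbers $\lambda_p(E)$, $c_p(X)$ is small. Connectedness of $[1,2]$ then gives a $p$ for which both are small. Both inequalities are attained up to absolute constants (see the end of Section \ref{sec:emb}).

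For Orlicz spaces the theorem takes the following form. We call $h$ almost increasing if $h(s)\le Ch(t)$ for some $C$ and all $0<s\le t\le1$, and almost decreasing if $1/h$ is almost increasing.

\begin{cor}\label{orlicz}
Let $M$ and $N$ be Orlicz functions. The spaces $\ell_M^n(\ell_N^n)$ embed uniformly into $L_1$ if and only if there is $p\in[1,2]$ such that $M(t)/t^p$ and $N(t)/t^2$ are almost decreasing and $N(t)/t^p$ is almost increasing.
\end{cor}

The sufficiency in this corollary is the Orlicz case sketched in \cite{S}. For general bases, concavity and convexity are not enough, and Schechtman's question has a negative answer.

\begin{satz}\label{endpoint}
Let $1<r<2$.

(i) There is a space $F$ with an $r$-convex $1$-symmetric basis such that $F$ embeds into $L_1$ and $\ell_r(F)$ does not.

(ii) There is a space $E$ with an $r$-concave $1$-unconditional basis such that $E$ embeds into $L_1$ and $E(\ell_r)$ does not.
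\end{satz}

The range of $r$ is complete: for $r=1$ and $r=2$ the answer is positive, since then $E$ is isomorphic to an $\ell_1$-space, respectively $F$ to a Hilbert space. The sketch in \cite{S} is stated for an Orlicz space $E$ and general $F$, and uses the assertion that an $r$-convex unconditional sequence in $L_1$ spans a space embeddable into $L_r$. The space in (i) shows that this assertion is incorrect. The sketch is valid when $F$ is also an Orlicz space, and the main theorem of \cite{S} is not affected.

The construction behind (i) still makes sense for $r=1$. There it gives a negative answer to Kwapie\'n's question \cite{Kw} whether every Banach subspace of $L_0$ embeds into $L_1$. The isometric version was settled by Koldobsky \cite{Ko}; for the isomorphic version see \cite{Ka,AKR}.

\begin{satz}\label{kwapien}
There is a Banach space with a $1$-symmetric basis that embeds into $L_s$ for every $0<s<1$ and does not embed into $L_1$.
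\end{satz}

\section{Preliminaries and combinatorial inequalities}

All spaces are real and nonzero, and $L_p=L_p[0,1]$. We write $f\sim g$ if $f/g$ is bounded above and below by positive constants depending only on the exponents involved. For separable $X$ and $p\ge1$, the usual ultraproduct argument shows that $c_p(X)<\infty$ if and only if $X$ embeds into $L_p$. For $1\le p\le r\le2$, $L_r$ is isometric to a subspace of $L_p$. We use Khintchine's inequality with constant $\sqrt2$.

An Orlicz function is a convex function $M:[0,\infty)\to[0,\infty)$ vanishing exactly at $0$. The space $\ell_M$ is the completion of the finitely supported sequences under $\norm x_M=\inf\{\rho>0:\sum_iM(|x_i|/\rho)\le1\}$. A space with a $1$-unconditional basis is $r$-convex if
$$
\Big\|\Big(\sum_k|x^k|^r\Big)^{1/r}\Big\|\le C\Big(\sum_k\norm{x^k}^r\Big)^{1/r}
$$
for all finite families $(x^k)$, the operations being coordinatewise. It is $r$-concave if the reverse inequality holds with some positive constant. By Minkowski's inequality, $E$ is $p$-concave with constant $\lambda_p(E)$.

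We quote two classical results.

\begin{lem}[\cite{BD}]\label{BD}
Let $1\le p\le2$. Then $\ell_N$ embeds into $L_p$ if and only if $N(t)/t^p$ is almost increasing and $N(t)/t^2$ is almost decreasing.
\end{lem}

\begin{lem}[\cite{Ma}]\label{Maurey}
Let $1<p<\infty$ and let $\mathcal H\subset L_1$ satisfy
$$
\int\Big(\sum_l|\alpha_lh_l|^p\Big)^{1/p}\le C\Big(\sum_l|\alpha_l|^p\Big)^{1/p}
$$
for all finite sequences $h_l\in\mathcal H$, $\alpha_l\in\R$. Then there is $g\ge0$ with $\int g\le1$ such that every $h\in\mathcal H$ vanishes a.e.\ on $\{g=0\}$ and satisfies $\int_{\{g>0\}}|h|^pg^{1-p}\le C^p$.
\end{lem}

An even function $G\ge0$ on a vector space with $G(0)=0$ is negative definite if $\sum c_ic_jG(x_i-x_j)\le0$ whenever $\sum c_i=0$. We use the following standard facts (see \cite[Chapter 3]{BCR} and \cite[Chapter 8]{BL}). Sums and integrals of negative definite functions are negative definite, and so is $\norm\cdot_v^v$ on $L_v$ for $0<v\le2$. If $G$ is negative definite, then $e^{-G}$ is positive definite, and for $c>0$ and $0<\beta<1$ the functions
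\begin{equation}\label{nd}
c(1-e^{-G/c})\sim\min\{c,G\},\qquad (1+G)^\beta-1\sim\min\{G,G^\beta\}
\end{equation}
are negative definite. The method of the next lemma goes back to \cite{BD}; see also \cite{AMM}.

\begin{lem}\label{ndembed}
Let $V$ be a normed space spanned by countably many vectors, $0<s<\rho\le2$, and let $G$ be negative definite on $V$. Assume that $G(x)\ge1/C$ for $\norm x\ge1$ and $G(x)\le C\norm x^\rho$ for $\norm x\le1$. Then $V$ embeds into $L_s$ with distortion depending only on $s,\rho,C$.
\end{lem}

\noindent{\bf Proof.}
The function $e^{-G}$ is positive definite and continuous at $0$, hence continuous. The theorems of Bochner and Kolmogorov give a linear map $T$ from $V$ to random variables with $\E\cos(Tx)=e^{-G(x)}$. Thus, with a constant $\kappa_s>0$,
$$
\E|Tx|^s=\kappa_s\int_0^\infty\big(1-e^{-G(tx)}\big)\frac{dt}{t^{1+s}} .
$$
For $\norm x=1$ the integral lies between $(1-e^{-1/C})/s$ and $C/(\rho-s)+1/s$.
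$\square$

\medskip
For $1<p\le2$, the letter $\theta$, with or without indices, denotes independent symmetric $p$-stable random variables with $\E|\theta|=1$. Thus $\sum\alpha_l\theta_l$ is distributed as $(\sum|\alpha_l|^p)^{1/p}\theta$. The next lemma is a variant of the familiar martingale and symmetrization argument for the concentration of norms.

\begin{lem}\label{cx}
Let $y_1,\dots,y_m\in X$ and $Z=\sum_l\theta_ly_l$. For every convex Lipschitz function $\varphi:\R\to\R$,
$$
\E\varphi\big(\norm Z-\E\norm Z\big)\le\E\varphi\Big(2^{1/p}\Big(\sum_l\norm{y_l}^p\Big)^{1/p}\theta\Big).
$$
\end{lem}

\noindent{\bf Proof.}
Let $f:\R^m\to\R$ be $\alpha_l$-Lipschitz in its $l$-th variable, write $f$ also for $f(\theta_1,\dots,\theta_m)$, and let $(\theta_l')$ be an independent copy of $(\theta_l)$. By stability it suffices to prove
$$
\E\varphi(f-\E f)\le\E\varphi\Big(\sum_l\alpha_l(\theta_l-\theta'_l)\Big).
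$$
The function $\psi(t)=\frac12(\varphi(t)+\varphi(-t))$ is nondecreasing on $[0,\infty)$. For $m=1$, Jensen's inequality and symmetry give
$$
\E\varphi(f-\E f)\le\E\psi\big(|f(\theta_1)-f(\theta_1')|\big)\le\E\psi\big(\alpha_1|\theta_1-\theta_1'|\big)=\E\varphi\big(\alpha_1(\theta_1-\theta_1')\big).
$$
For $m>1$ let $\bar f$ be the expectation of $f$ with respect to $\theta_m$. The case $m=1$, applied conditionally to a translate of $\varphi$, gives
$$
\E\varphi(f-\E f)\le\E\varphi\big(\alpha_m(\theta_m-\theta_m')+\bar f-\E\bar f\big).
$$
Now condition on $\theta_m,\theta'_m$ and apply the induction hypothesis to $\bar f$.
$\square$

\medskip
We turn to the combinatorial inequalities, which are needed for Theorems \ref{endpoint} and \ref{kwapien}. They are in the spirit of \cite{KS1,KS2}. A subset $S$ of $\{1,\dots,n\}^2$ is a \emph{$(k,l)$-set} if it meets exactly $k$ rows and each of these in exactly $l$ places. We write $\Ave_{k,l}$ for the average over all $(k,l)$-sets.

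\begin{lem}\label{sample}
Let $(w_{ij})$ be a nonnegative $n\times n$ matrix, $1\le k,l\le n$, and
$$
\Lambda=\min\Big\{1,\frac kn\sum_i\min\Big\{1,\frac ln\sum_j\min\{1,w_{ij}\}\Big\}\Big\}.
$$
Then $\frac19\Lambda\le\Ave_{k,l}\min\{1,\sum_{(i,j)\in S}w_{ij}\}\le\Lambda$.
\end{lem}

\noindent{\bf Proof.}
Let $R$ be a finite sum of $[0,1]$-valued random variables with nonpositive pairwise covariances, and $\mu=\E R$. Then $\E R^2\le\mu+\mu^2$. By the Cauchy--Schwarz inequality, $\mu^2\le\E\frac R{1+R}\cdot(2\mu+\mu^2)$. Together with Jensen's inequality this gives
$$
\tfrac13\min\{1,\mu\}\le\frac\mu{2+\mu}\le\E\min\{1,R\}\le\min\{1,\mu\}.
$$
A random $(k,l)$-set is obtained from a random $k$-element set $I$ of rows and independent random $l$-element sets $J_1,\dots,J_n$. Apply the last estimate first to $\sum_j1_{\{j\in J_i\}}\min\{1,w_{ij}\}$ for each $i$, and then to $\sum_i1_{\{i\in I\}}\min\{1,\sum_{j\in J_i}w_{ij}\}$.
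$\square$

\begin{lem}\label{stair}
Let $B:(0,\infty)\to[0,\beta]$ be nondecreasing and $H(\xi,\zeta)=\min\{\xi,B(\zeta)\}$. Let $q>1$ and let $\xi_m,\zeta_m>0$ satisfy $\xi_{m+1}=q\xi_m$, $\zeta_{m+1}=\zeta_m/q$. Then there are $\rho_m\ge0$ with $\sum_m\rho_m\le\beta$ and
$$
H(\xi_m,\zeta_m)\le H(\xi_m/q,\zeta_m)+H(\xi_m,\zeta_m/q)+\rho_m .
$$
\end{lem}

\noindent{\bf Proof.}
We may take $\rho_m=0$ unless both $\xi_m/q<B(\zeta_m)$ and $B(\zeta_m/q)<\xi_m$. If this happened for two indices $m<m'$, we would have
$$
\xi_m\le\xi_{m'}/q<B(\zeta_{m'})\le B(\zeta_m/q)<\xi_m .
$$
So it happens at most once, and for that index we take $\rho_m=\beta$.
$\square$

\begin{lem}\label{comb}
Let $K\ge1$ and $q\ge2$ be integers and
$$
n=q^{2K+1},\qquad k_m=q^{2(K-m)+1},\qquad l_m=q^m\qquad(1\le m\le K),
$$
so that $k_ml_m^2=n$. For $0<\alpha<1$ and a nonnegative $n\times n$ matrix $(w_{ij})$ put
$$
W(k,l)=\Ave_{k,l}\Big(\sum_{(i,j)\in S}w_{ij}\Big)^\alpha,\qquad P(k,l)=\frac{W(k,l)}{kl},\qquad Q(k,l)=\frac{W(k,l)}{(kl)^\alpha}.
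$$
Then
\begin{align}
\sum_{m=1}^KP(k_m,l_m)&\le P(1,1)+9\sum_{m=1}^K\big(P(qk_m,l_m)+P(k_m/q,ql_m)\big),\label{P}\\
\sum_{m=1}^KQ(l_m,k_m)&\le K^{1-\alpha}Q(n,n)+9\sum_{m=1}^K\big(Q(l_m/q,qk_m)+Q(l_m,k_m/q)\big).\label{Q}
\end{align}
\end{lem}

\noindent{\bf Proof.}
Let $d\mu(t)=\alpha(1-\alpha)t^{-1-\alpha}dt$ on $(0,\infty)$. Then $z^\alpha=\int\min\{1,tz\}\,d\mu(t)$ for $z\ge0$. By Lemma \ref{sample}, $W\le\widetilde W\le9W$, where
$$
\widetilde W(k,l)=\int\min\Big\{1,\frac kn\sum_i\min\Big\{1,\frac ln\sum_j\min\{1,tw_{ij}\}\Big\}\Big\}\,d\mu(t).
$$
To prove (\ref{P}), put $B_t(\zeta)=\sum_i\min\{\zeta,\sum_j\min\{1,tw_{ij}\}\}$ and $H_t(\xi,\zeta)=\min\{\xi,B_t(\zeta)\}$. Then
$$
\frac{\widetilde W(k,l)}{kl}=\frac1{n^2}\int H_t\Big(\frac{n^2}{kl},\frac nl\Big)\,d\mu(t).
$$
The pair $(k_m,l_m)$ corresponds to $(\xi_m,\zeta_m)=(nl_m,n/l_m)$. The pairs $(qk_m,l_m)$ and $(k_m/q,ql_m)$ correspond to $(\xi_m/q,\zeta_m)$ and $(\xi_m,\zeta_m/q)$. Apply Lemma \ref{stair} with $\beta_t=\sum_{i,j}\min\{1,tw_{ij}\}$, sum over $m$ and integrate. Since $n^{-2}\int\beta_t\,d\mu=P(1,1)$, we get (\ref{P}).

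To prove (\ref{Q}), put $H_{i,t}(\xi,\zeta)=\min\{\xi,\sum_j\min\{\zeta,tw_{ij}\}\}$. Replacing $t$ by $tn^2/(kl)$ in the definition of $\widetilde W$ gives
$$
\frac{\widetilde W(k,l)}{(kl)^\alpha}=\frac1{n^{2\alpha}}\int\min\Big\{1,\sum_iH_{i,t}\Big(\frac kn,\frac{kl}{n^2}\Big)\Big\}\,d\mu(t).
$$
Now $(l_m,k_m)$ corresponds to $(\xi_m,\zeta_m)=(l_m/n,1/(nl_m))$, while $(l_m/q,qk_m)$ and $(l_m,k_m/q)$ correspond to $(\xi_m/q,\zeta_m)$ and $(\xi_m,\zeta_m/q)$. Apply Lemma \ref{stair} to each row, with $\beta=t\sum_jw_{ij}$, and sum over $i$. The resulting remainders $\rho_m$ satisfy $\sum_m\rho_m\le t\Sigma$, where $\Sigma=\sum_{i,j}w_{ij}$. The function $\min\{1,\cdot\}$ is subadditive and concave, so the remainders contribute at most
$$
\sum_{m=1}^K\min\{1,\rho_m\}\le K\min\{1,t\Sigma/K\}
$$
to the sum of the integrands. Finally,
$$
n^{-2\alpha}\int K\min\{1,t\Sigma/K\}\,d\mu(t)=K^{1-\alpha}Q(n,n).\qquad\square
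$$

\section{The Embedding of $E(X)$ into $L_1$}\label{sec:emb}

We begin with the dichotomy for a fixed exponent.

\begin{proposition}\label{dich}
Let $E$ and $X$ be finite-dimensional and let $T:E(X)\to L_1$ be linear with $\norm z\le\norm{Tz}_1\le D\norm z$. Then for every $1<p\le2$,
$$
\lambda_p(E)\le3D\qquad\text{or}\qquad c_p(X)\le3D .
$$
\end{proposition}

\noindent{\bf Proof.}
Identify $E$ with $\R^n$ and write $T((z_i)_i)=\sum_iT_iz_i$ with $T_i:X\to L_1$. For a finite sequence $\mathbf y=(y_l)$ in $X$ let $|\mathbf y|=(\sum_l\norm{y_l}^p)^{1/p}$. Define
$$
a=\max_{\norm x_E=1}\E\norm{(x_i\theta_i)_i}_E,\qquad b=\sup_{|\mathbf y|=1}\E\Big\|\sum_l\theta_ly_l\Big\|_X .
$$
Both numbers are positive, and they are finite because the dimensions are finite. For $x\in E$ and $\mathbf y$ as above let $Z_i=\sum_l\theta_{il}y_l$ and
$$
\Psi(x,\mathbf y)=\E\big\|(x_i\norm{Z_i})_i\big\|_E,\qquad
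\Phi(x,\mathbf y)=\int_0^1\Big(\sum_i\sum_l|x_iT_iy_l|^p\Big)^{1/p}.
$$
By stability and Fubini's theorem, $\Phi(x,\mathbf y)=\E\norm{T((x_iZ_i)_i)}_1$. Hence
\begin{equation}\label{PhiPsi}
\Psi(x,\mathbf y)\le\Phi(x,\mathbf y)\le D\,\Psi(x,\mathbf y).
\end{equation}
The $Z_i$ are independent, and the norm of $E$ is convex and Lipschitz in each coordinate. The triangle inequality and Lemma \ref{cx}, applied to one coordinate after another, give
\begin{align}
\Psi(x,\mathbf y)&\le\norm x_E\,\E\norm{Z_1}+\E\big\|\big(x_i(\norm{Z_i}-\E\norm{Z_i})\big)_i\big\|_E\notag\\
&\le\norm x_E\,\E\norm{Z_1}+2^{1/p}|\mathbf y|\,\E\norm{(x_i\theta_i)_i}_E\ \le\ (b+2a)\norm x_E|\mathbf y| .\label{up}
\end{align}

Suppose first that $a\le b$. Fix $b'<b$ and $\mathbf y$ with $|\mathbf y|=1$ and $\E\norm{Z_1}\ge b'$. By Jensen's inequality, $\Psi(x,\mathbf y)\ge b'\norm x_E$. With $\eta_i=(\sum_l|T_iy_l|^p)^{1/p}$, the estimates (\ref{PhiPsi}) and (\ref{up}) yield
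$$
b'\norm x_E\le\int_0^1\Big(\sum_i|x_i\eta_i|^p\Big)^{1/p}\le3bD\norm x_E,\qquad x\in E.
$$
Letting $b'\to b$ we obtain $\lambda_p(E)\le3D$.

Suppose now that $b\le a$. Fix a unit vector $x$ at which $a$ is attained, and for $y\in X$ let $h_y=(\sum_i|x_iT_iy|^p)^{1/p}$. For the one-term sequence $(y)$ we have $\Psi(x,(y))=a\norm y$. So (\ref{PhiPsi}) and (\ref{up}) give
$$
\int h_y\ge a\norm y,\qquad\int\Big(\sum_lh_{y_l}^p\Big)^{1/p}\le3aD|\mathbf y| .
$$
Let $g$ be given by Lemma \ref{Maurey} for $\mathcal H=\{h_y:\norm y=1\}$. Define a linear map $U:X\to\ell_p^n(L_p)$ by $Uy=(x_i\,g^{1/p-1}\,T_iy)_i$ on $\{g>0\}$, and $0$ elsewhere. By H\"older's inequality,
$$
a\norm y\le\int h_y\le\Big(\int_{\{g>0\}}h_y^pg^{1-p}\Big)^{1/p}=\norm{Uy}\le3aD\norm y .
$$
Since $\ell_p^n(L_p)$ is isometric to $L_p$, we obtain $c_p(X)\le3D$.
$\square$

\begin{cor}\label{both}
Under the hypotheses of Proposition \ref{dich}, the set of all $p\in[1,2]$ with $\lambda_p(E)\le3D$ and $c_p(X)\le3D$ is compact and nonempty.
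\end{cor}

\noindent{\bf Proof.}
Let $I_E$ and $I_X$ be the sets of $p\in[1,2]$ with $\lambda_p(E)\le3D$ and $c_p(X)\le3D$, respectively. With $n=\dim E$ we have $\lambda_r(E)\le n^{|1/p-1/r|}\lambda_p(E)$ for all $p,r$, so $I_E$ is closed.

Let $p_k\in I_X$ converge to $p$ and identify $X$ with $\R^m$. There are finite measures $\mu_k$ on the Euclidean unit sphere with
$$
\norm y^{p_k}\le\int|\langle y,\xi\rangle|^{p_k}d\mu_k(\xi)\le(3D+1/k)^{p_k}\norm y^{p_k}.
$$
Their masses are bounded, because $\sum_j|\xi_j|^{p_k}\ge1$ on the sphere. A weak$^*$ limit point shows that $p\in I_X$. So $I_X$ is closed.

Since $X$ is isometric to a subspace of $E(X)$, we have $1\in I_X$. Fix a unit vector $y\in X$. By Khintchine's inequality and unconditionality,
$$
\norm x_E\le\int\Big(\sum_i|x_iT_iy|^2\Big)^{1/2}\le\sqrt2D\norm x_E,
$$
so $2\in I_E$. By Proposition \ref{dich} the two nonempty closed sets cover $[1,2]$. Therefore they intersect.
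$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Let $E_n$ be the span of $e_1,\dots,e_n$, and let $X_0$ run through the nonzero finite-dimensional subspaces of $X$. By approximation, $c_1(E(X))=\sup c_1(E_n(X_0))$.

For the right hand inequality, let $\eta_1,\dots,\eta_n$ be as in the definition of $\lambda_p(E)$, with constant $D_1$, and let $U:X_0\to L_p$ have distortion $D_2$. The map $(y_i)_i\mapsto(\eta_i(\cdot)Uy_i)_i$ embeds $E_n(X_0)$ into $L_1(\ell_p^n(L_p))$ with distortion at most $D_1D_2$. The latter space is isometric to a subspace of $L_1$.

For the left hand inequality we may assume $c_1(E(X))<\infty$. For $D>c_1(E(X))$, the sets
$$
\{p\in[1,2]:\lambda_p(E_n)\le3D,\ c_p(X_0)\le3D\}
$$
are compact and nonempty by Corollary \ref{both}. They shrink as $n$ and $X_0$ increase and $D$ decreases. So they have a common point $p$, and $\max\{\lambda_p(E),c_p(X)\}\le3c_1(E(X))$.
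$\square$

\medskip
\noindent{\bf Proof of Corollary \ref{orlicz}.}
We have $\sup_nc_1(\ell_M^n(\ell_N^n))=c_1(\ell_M(\ell_N))$. By Theorem \ref{main} and Lemma \ref{BD}, it remains to show that $\lambda_p(\ell_M)<\infty$ if and only if $M(t)/t^p$ is almost decreasing. We convexify as in \cite{S}. Let $\nu=2/p\in[1,2]$ and $\widetilde M(t)=M(t^\nu)$. With $f_i=|\eta_i|^{1/\nu}$,
$$
\norm x_{\widetilde M}^\nu=\norm{(|x_i|^\nu)_i}_M,\qquad
\int\Big(\sum_ix_i^2f_i^2\Big)^{\nu/2}=\int\Big(\sum_i\big||x_i|^\nu\eta_i\big|^p\Big)^{1/p}.
$$
By Khintchine's inequality, $\lambda_p(\ell_M)<\infty$ is therefore equivalent to $c_\nu(\ell_{\widetilde M})<\infty$. The function $\widetilde M(t)/t^\nu$ is nondecreasing because $M$ is convex. By Lemma \ref{BD}, the condition thus says that $\widetilde M(t)/t^2$, or equivalently $M(t)/t^p$, is almost decreasing.
$\square$

\medskip
\noindent{\bf Remark.}
For $E=\R$ the left hand inequality of Theorem \ref{main} is an equality up to the factor $3$. For $E=\ell_2^n$ and $X=\ell_1^n$, both $\lambda_{4/3}(E)$ and $c_{4/3}(X)$ are at most $n^{1/4}$, while $c_1(E(X))\ge c\sqrt n$ by \cite{KS2}. So the right hand inequality is attained up to a constant, and the product cannot be replaced by the maximum.

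Nor can the maximum be replaced by the product. Let $E=\ell_2^{n^2}\oplus_1\ell_{4/3}$ and $X=\ell_1^n\oplus_1\ell_{4/3}$. Splitting $E(X)$ into its four natural summands gives $c_1(E(X))\le C\sqrt n$. On the other hand, $\lambda_p(E)c_p(X)$ is finite only for $p=4/3$, and then it is at least $n^{1/2}\cdot n^{1/4}$, by concavity and type.

\section{The Endpoint Case}

We treat two cases together. Fix $1\le r<2$, and choose $\delta>0$ so small that the exponents $u,v$ below lie in $(1,2)$.
\begin{align*}
&\text{Case A:}&&\tfrac1u=\tfrac1r-\delta,&&\tfrac1v=\tfrac1r-2\delta,&&\text{so that } r<u<v;\\
&\text{Case B } (r>1):&&\tfrac1u=\tfrac1r+2\delta,&&\tfrac1v=\tfrac1r+\delta,&&\text{so that } u<v<r.
\end{align*}
Let $(t_i)$ be a sequence in which each of the numbers $n^\delta$ (Case A) or $n^{-\delta}$ (Case B), $n\in\N$, occurs infinitely often. For a finitely supported matrix $z$ with rows $z_i$ put $[z]=(\sum_it_i^u\norm{z_i}_v^u)^{1/u}$. Let $Y$ be the completion of the finitely supported matrices under
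$$
\norm x_Y=\inf\{\norm y_r+[z]:x=y+z\},
$$
where $\norm y_r$ is the $\ell_r$-norm of all entries. The matrix units form a $1$-unconditional basis. It suffices to consider decompositions $y=hx$, $z=(1-h)x$, with entrywise products and $0\le h\le1$.

In Case A both $\norm\cdot_r$ and $[\,\cdot\,]$ are $r$-convex with constant $1$. Decomposing each $x^k$ separately shows that $Y$ is $r$-convex with constant $2$. In Case B both norms are $r$-concave with constant $1$. Given $h$ for $(\sum_k|x^k|^r)^{1/r}$, we use the same $h$ for every $x^k$ and find that $Y$ is $r$-concave.

\begin{proposition}\label{Yembeds}
In Case A, $Y(L_v)$ embeds into $L_s$ for every $0<s<r$. In Case B, $Y$ embeds into $L_1$.
\end{proposition}

\noindent{\bf Proof.}
For a finitely supported sequence $x$ let
$$
g_t(x)=\inf\{\norm y_r^r+t^u\norm z_v^u:x=y+z\}.
$$
Restricting to disjointly supported $y,z$ changes this by a factor of at most $4$. Put
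$$
\gamma=2r,\ \ \omega(\xi)=\min\{1,\xi^v\}\ \ \text{(Case A)},\qquad
\gamma=-r,\ \ \omega(\xi)=\min\{\xi^2,\xi^v\}\ \ \text{(Case B)}.
$$
In both cases $\gamma$ and $r-v$ have opposite signs, and $\gamma v/(\gamma+v-r)=u$. We claim that
\begin{equation}\label{rep}
g_1(x)\sim I(x):=\int_0^\infty\min\Big\{\tau^\gamma,\ \tau^r\sum_j\omega(|x_j|/\tau)\Big\}\frac{d\tau}\tau .
\end{equation}
The second entry of the minimum divided by the first is a decreasing function of $\tau$ in Case A. It is increasing in Case B, since $2r>2$. Let $J_\sigma=(\sigma,\infty)$ in Case A and $J_\sigma=(0,\sigma)$ in Case B. It follows that
$$
I(x)=\inf_{\sigma>0}\Big\{\frac{\sigma^\gamma}{|\gamma|}+\sum_j\int_{J_\sigma}\tau^r\omega(|x_j|/\tau)\frac{d\tau}\tau\Big\}.
$$
The function $\tau^r\omega(1/\tau)$ equals $\min\{\tau^r,\tau^{r-v}\}$ in Case A and $\min\{\tau^{r-2},\tau^{r-v}\}$ in Case B. In each case the two exponents have opposite signs, so
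$$
\int_{J_\sigma}\tau^r\omega(|x_j|/\tau)\frac{d\tau}\tau\sim\min\{|x_j|^r,\sigma^{r-v}|x_j|^v\}.
$$
Hence, with the first infimum taken over disjoint decompositions,
$$
I(x)\sim\inf_{x=y+z}\Big(\norm y_r^r+\inf_{\sigma>0}\big(\sigma^\gamma+\sigma^{r-v}\norm z_v^v\big)\Big)\sim\inf_{x=y+z}\big(\norm y_r^r+\norm z_v^u\big).
$$
This proves (\ref{rep}).

By (\ref{nd}), the function $f\mapsto\omega(\norm f_v/\tau)$ on $L_v$ in Case A, and $\xi\mapsto\omega(|\xi|/\tau)$ on $\R$ in Case B, is equivalent to a negative definite function. Applying (\ref{nd}) once more, the same holds for the integrand in (\ref{rep}), with constants independent of $\tau$. So it holds for $g_1$; in Case A we regard $g_1$ as the function $(f_j)\mapsto g_1((\norm{f_j}_v)_j)$ of $L_v$-valued sequences. Moreover $g_t(x)=\kappa^{-r}g_1(\kappa x)$, where $\kappa^{u-r}=t^u$, so it holds for all $g_t$ with the same constants. Thus
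$$
G(x)=\sum_ig_{t_i}(x_i)=\inf\{\norm y_r^r+[z]^u:x=y+z\}
$$
is equivalent to a negative definite function on the finitely supported elements of $Y(L_v)$, respectively $Y$. Clearly $G(x)\ge1/4$ if $\norm x\ge1$, and $G(x)\le2\norm x^{\min\{r,u\}}$ if $\norm x\le1$. Apply Lemma \ref{ndembed} to a dense subspace spanned by countably many finitely supported elements.
$\square$

\begin{proposition}\label{Ynot}
In Case A, $c_r(Y)=\infty$. In Case B, $\lambda_r(Y)=\infty$.
\end{proposition}

\noindent{\bf Proof.}
Let $K,q,n,k_m,l_m$ be as in Lemma \ref{comb}. Choose $n$ rows with $t_i=n^{\delta}$ in Case A and $t_i=n^{-\delta}$ in Case B. Let $Y_n$ consist of the matrices supported on these rows and the first $n$ columns. Let $S$ be a $(k,l)$-set in this block. Averaging a decomposition of $1_S$ over the permutations of $S$ that map rows to rows, we may assume that both parts are multiples of $1_S$. Therefore $\norm{1_S}_Y=\min\{\norm{1_S}_r,[1_S]\}$, that is,
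\begin{equation}\label{flat}
\frac{\norm{1_S}_Y}{(kl)^{1/r}}=
\begin{cases}
\min\{1,(n/(kl^2))^\delta\}&\text{in Case A},\\
\min\{1,(k^2l/n)^\delta\}&\text{in Case B}.
\end{cases}
\end{equation}

In Case A, suppose that $f_{ij}\in L_r$ satisfy $\norm x_Y\le\norm{\sum x_{ij}f_{ij}}_r\le D\norm x_Y$ on $Y_n$. By Khintchine's inequality,
$$
\norm{1_S}_Y^r\le\int\Big(\sum_{(i,j)\in S}f_{ij}^2\Big)^{r/2}\le2D^r\norm{1_S}_Y^r .
$$
Apply (\ref{P}) pointwise with $w_{ij}=f_{ij}^2$ and $\alpha=r/2$, and integrate. The quotient (\ref{flat}) equals $1$ at $(1,1)$ and at $(k_m,l_m)$. It equals $q^{-\delta}$ at $(qk_m,l_m)$ and at $(k_m/q,ql_m)$. Hence
\begin{equation}\label{lower}
K\le2D^r\big(1+18Kq^{-\delta r}\big).
\end{equation}
Choosing $q$ with $q^{\delta r}\ge18K$ gives $c_r(Y_n)^r\ge K/4$. Since $K$ is arbitrary, $c_r(Y)=\infty$.

In Case B, suppose that $D>\lambda_r(Y)$. Then there are $\eta_{ij}\in L_1$ with
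$$
\norm x_Y\le\int\Big(\sum_{i,j}|x_{ij}\eta_{ij}|^r\Big)^{1/r}\le D\norm x_Y,\qquad x\in Y_n.
$$
Apply (\ref{Q}) pointwise with $w_{ij}=|\eta_{ij}|^r$ and $\alpha=1/r$, and integrate. The quotient (\ref{flat}) equals $1$ at $(n,n)$ and at $(l_m,k_m)$. It equals $q^{-\delta}$ at $(l_m/q,qk_m)$ and at $(l_m,k_m/q)$. Hence
$$
K\le D\big(K^{1-1/r}+18Kq^{-\delta}\big).
$$
Letting $q\to\infty$ gives $D\ge K^{1/r}$ for every $K$, which is impossible.
$\square$

\medskip
To pass to a symmetric basis we use the interpolation construction of Davis \cite{D}, which was applied to subspaces of $L_1$ by Maurey and Schechtman \cite{MS}.

\begin{cor}\label{sym}
Let $1\le r<2$. There is a Banach space $F$ with an $r$-convex $1$-symmetric basis that embeds into $L_s$ for every $0<s<r$ and does not embed into $L_r$.
\end{cor}

\noindent{\bf Proof.}
Let $Y$ be the space of Case A and let $(f_k)_{k\ge1}$ be an enumeration of its basis, normalized. Fix $v<\nu<2$. Choose integers $n_k$ growing so fast that the numbers $m_k=n_k^{(1/\nu-1/2)/2}$ satisfy $\sum_k1/m_k<\infty$ and $\sum_k\sum_{j<k}m_j/m_k\le1/2$. For finitely supported sequences $x$ define
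$$
\norm x_{(k)}=\inf\{m_k^{-1}\norm y_\nu+m_k\norm z_2:x=y+z\},\qquad\norm x_F=\Big\|\sum_k\norm x_{(k)}f_k\Big\|_Y .
$$
The series converges because $\norm x_{(k)}\le\norm x_\nu/m_k$. The unit vectors form a $1$-symmetric basis of the completion $F$. As before, each $\norm\cdot_{(k)}$ is $r$-convex with constant $2$. Since $Y$ is $r$-convex, so is $F$.

Next,
$$
\inf_{x=y+z}\big(\norm{y/m_k}_\nu^\nu+\norm{m_kz}_2^2\big)\sim\sum_j\min\{|x_j/m_k|^\nu,|m_kx_j|^2\}.
$$
After rescaling the variable and the function, (\ref{nd}) shows that the right hand side is equivalent to a negative definite function, uniformly in $k$. As in the proof of Proposition \ref{Yembeds}, Lemma \ref{ndembed} applies, now with $\rho=\nu$ and $s=v$. So the norms $\norm\cdot_{(k)}$ embed uniformly into $L_v$. Hence $F$ embeds into $Y(L_v)$, and therefore into $L_s$ for $0<s<r$.

Finally, take disjoint sets $S_k\subset\N$ with $|S_k|=n_k$ and put $b_k=m_kn_k^{-1/\nu}1_{S_k}$. Then $\norm{b_k}_\nu=m_k$ and $\norm{b_k}_2=1/m_k$. By averaging, $\norm{b_k}_{(j)}=\min\{m_k/m_j,m_j/m_k\}$. For a finite sum $x=\sum_k\alpha_kb_k$ this gives
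$$
|\alpha_j|\le\norm x_{(j)}\le|\alpha_j|+\max_k|\alpha_k|\sum_{k\ne j}\min\{m_k/m_j,m_j/m_k\}.
$$
Thus $\norm{\sum\alpha_kf_k}_Y\le\norm x_F\le2\norm{\sum\alpha_kf_k}_Y$. So $F$ contains a copy of $Y$, and $c_r(F)=\infty$ by Proposition \ref{Ynot}.
$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{endpoint}.}
(i) The space $F$ of Corollary \ref{sym} embeds into $L_1$, because $r>1$. If $\ell_r(F)$ did so too, Theorem \ref{main} would give $p$ with $\lambda_p(\ell_r)<\infty$ and $c_p(F)<\infty$. Then $\ell_r$ is $p$-concave, so $p\ge r$ and $c_r(F)\le c_p(F)<\infty$. This is a contradiction.

(ii) Let $E$ be the space $Y$ of Case B. It is $r$-concave and embeds into $L_1$. If $E(\ell_r)$ embedded into $L_1$, there would be $p$ with $\lambda_p(E)<\infty$ and $c_p(\ell_r)<\infty$. The second condition forces $p\le r$, since $L_p$ has type $p$. On the rows with $t_i=1$ the norm of $E$ is the $\ell_r$-norm, because $u,v<r$. So the first condition forces $p\ge r$. Thus $\lambda_r(E)<\infty$, contrary to Proposition \ref{Ynot}.
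$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{kwapien}.}
This is Corollary \ref{sym} with $r=1$.
$\square$

\medskip
\noindent{\bf Remark.}
Take $r=1$ and let $q$ be the least integer with $q^\delta\ge18K$. Then (\ref{lower}) gives $c_1(Y_n)\ge c\log n/\log\log n$ for infinitely many $n$, although the $n^2$-dimensional spaces $Y_n$ embed uniformly into $L_{1/2}$. By \cite{AKR}, uniform embeddability into $L_{1/2}$ implies $c_1(Y_n)\le C\log n$. So the example is extremal up to the factor $\log\log n$.

\end{document}
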